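\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\HH}{{\bf H}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\bf F}}
\newcommand{\OO}{{\cal O}}
\newcommand{\cj}{\mathit{conj}}
\newcommand{\pf}{\noindent{\em\underline{Proof}}. }
\newcommand{\eop}{\hfill$\Box$\medskip}
\begin{document}

\title{Negatively curved four-manifolds without symplectic finite coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of whether every closed negatively curved 4-manifold
has a symplectic finite covering. We show that the answer is negative, even for
almost quarter-pinched metrics. In our examples the Seiberg--Witten invariants
of all finite coverings vanish for both orientations.
\end{abstract}

\section{Introduction}

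Every closed hyperbolic 3-manifold has a finite covering which fibres over the
circle \cite{Ag}. In dimension four the natural counterpart of a fibration is
a symplectic form. For instance, $S^1\times Y$ is symplectic exactly when the
closed oriented 3-manifold $Y$ fibres \cite{FV}. So it is natural to ask whether
every closed 4-manifold of negative sectional curvature has a symplectic
finite covering.

A negative answer is predicted by the conjecture of LeBrun \cite{L} that the
Seiberg--Witten invariants of closed real hyperbolic 4-manifolds vanish. Indeed,
by the theorem of Taubes \cite{T} it is enough to find a negatively curved
manifold with $b^+,b^-\geq2$ whose invariants vanish
\begin{description}
\item[$(i)$] for one orientation,
\item[$(ii)$] for the opposite orientation,
\item[$(iii)$] for both orientations of every finite covering.
\end{description}
Agol and Lin \cite{AL} constructed hyperbolic manifolds with properties $(i)$
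and $(ii)$, and explicit examples were given by Battista, Ferrari and Santoro
\cite{BFS}. Their proofs use a separating hypersurface which is an L-space.
This condition is not inherited by finite coverings. As far as we know, no
negatively curved manifold with property $(iii)$ has been found.

In this paper we construct such manifolds (theorem 1). Their curvature lies in
$[-4-\varepsilon,-1]$, and they have connected coverings of every finite degree.
They are not real hyperbolic, so LeBrun's conjecture itself is not decided here.

We use an obstruction which does pass to coverings: an embedded oriented surface
$F$ with $F\circ F>-\chi(F)>0$, which violates the adjunction inequality.
Such surfaces occur in the topology of real algebraic surfaces. In the quotient
of a complex surface by complex conjugation, a component $F$ of the real part has
self-intersection $-2\chi(F)$. This calculation enters the proofs of
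Rokhlin-type congruences by Marin \cite{Ma} and Mikhalkin \cite{Mi}, and its use
for the vanishing of gauge-theoretic invariants of the quotient goes back to
Wang \cite{W}. It takes care of one orientation. For the other one we divide
also by a complex reflection of order 3. Thus our manifolds are quotients of
complex hyperbolic surfaces by the symmetric group $S_3$. The fixed surfaces of
this action must be disjoint, and we need an orientable surface of each of the
two kinds in the quotient. Both conditions are achieved by arithmetic means.

Theorem 2 provides the metric on such a quotient when the fixed surfaces are far
from each other. The idea of changing a cone angle inside a wide tube is due to
Gromov and Thurston \cite{GT}. Warped metrics around complex and real geodesic
planes in the complex hyperbolic space were studied by Belegradek \cite{B} and
Minemyer \cite{M1}. The slow untwisting of the Heisenberg geometry, which we use
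to keep the pinching close to $1/4$, appears in Minemyer's work \cite{M2} on
coverings branched along complex hypersurfaces. In a quotient the normal Euler
number grows in absolute value, and we need in addition a quarter-pinched metric
near the core of the tube. It is given in lemma 2. For general negatively curved
metrics on vector bundles see Anderson \cite{An}.

\section{Notations and statements of the theorems}

Manifolds and coverings are assumed to be connected. For a closed oriented
4-manifold, $\chi$ stands for the Euler characteristic, $b^+$ and $b^-$ for the
inertia indices of the intersection form $\circ$, and $\sigma=b^+-b^-$.

Let $\HH$ be the complex hyperbolic plane with sectional curvature in $[-4,-1]$,
with its complex structure $J$ and complex orientation. Each isometry of $\HH$ is
holomorphic or antiholomorphic, and hence preserves the orientation.
A {\em real reflection} is an antiholomorphic isometry of order 2. Its fixed set
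is a totally real geodesic plane of curvature $-1$. By a {\em complex
reflection} we always mean a holomorphic isometry of order 3 whose fixed set is
a complex geodesic plane; this plane has curvature $-4$. The fixed set of a
reflection is called its {\em mirror}.

We call a discrete cocompact group $\Lambda$ of isometries of $\HH$
{\em $D$-separated} if
\begin{itemize}
\item it contains a reflection,
\item the stabilizer of each point is trivial or generated by one reflection,
\item the distance between any two distinct mirrors of reflections in $\Lambda$
is greater than $2D$.
\end{itemize}
Let $P$ be such a mirror and $\Lambda_P$ be its stabilizer. The subgroup $Z_P$
fixing $P$ pointwise has order 2 or 3, and $\Lambda_P/Z_P$ acts freely on $P$.
The image of $P$ in $M=\HH/\Lambda$ is the closed surface $F=P/\Lambda_P$, and
$\chi(F)<0$. Since $Z_P$ rotates the normal disks of $P$, the image of the
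$D$-neighbourhood of $P$ is a disk bundle over $F$. This makes $M$ a smooth
closed oriented 4-manifold.

\begin{theorem}
For every $\varepsilon>0$ there are infinitely many pairwise non-homeomorphic
closed orientable Riemannian 4-manifolds $M$ with sectional curvature in
$[-4-\varepsilon,-1]$ and $b_1(M)>0$ such that every finite covering $M'$ of $M$
has the following properties.
\begin{description}
\item[a)] For either orientation, $b^+(M')\geq2$ and all Seiberg--Witten
invariants of $M'$ vanish.
\item[b)] $M'$ admits no symplectic form.
\end{description}
\end{theorem}

\begin{theorem}
For every $\varepsilon>0$ and every integer $b$ there is $D$ such that for any
$D$-separated group $\Lambda$ the manifold $M=\HH/\Lambda$ has the following
properties.
\begin{description}
\item[a)] If the image $F$ of a mirror is orientable, then $F\circ F=-2\chi(F)$
for a real mirror and $F\circ F=\frac32\chi(F)$ for a complex mirror.
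\item[b)] $M$ has a Riemannian metric with sectional curvature in
$[-4-\varepsilon,-1]$.
\item[c)] $b^+(M)\geq b$ and $b^-(M)\geq b$.
\end{description}
\end{theorem}

\section{Proof of theorem 2}

Let $P$ be a mirror and $S$ be its unit normal bundle. The normal exponential map
identifies $\HH\setminus P$ with $(0,\infty)\times S$, the first coordinate $t$
being the distance to $P$. The group $SO_0(2,1)$ in the real case, and $SU(1,1)$
in the complex case, acts on $\HH$ preserving $P$ and acts simply transitively on
$S$. Fix a vector $\xi\in S$ at a point $o\in P$ and use it to identify $S$ with
this group.

Give $P$ the rescaled metric of curvature $-1$. Let $X_1$ generate the rotation
of $P$ about $o$ with unit speed. Let $X_2,X_3$ generate the unit speed
translations along two orthogonal geodesics through $o$. In the real case we take
$X_3$ in the direction $J\xi$. With a suitable sign of $X_1$,
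\[
[X_2,X_3]=-X_1,\qquad [X_3,X_1]=X_2,\qquad [X_1,X_2]=X_3 .
\]
Let $\theta_1,\theta_2,\theta_3$ be the dual left-invariant forms on $S$. We
consider metrics
\begin{equation}\label{metric}
dt^2+f_1(t)^2\theta_1^2+f_2(t)^2\theta_2^2+f_3(t)^2\theta_3^2 .
\end{equation}
The field $X_1$ turns the normal plane at $o$ with speed 1 in the real case and
$1/2$ in the complex case. Along a geodesic of $\HH$, the curvature is $-4$ in
the direction $J\partial_t$ and $-1$ in the orthogonal directions. Therefore the
Jacobi equation shows that the metric of $\HH$ has the form (\ref{metric}) with
\begin{equation}\label{tube}
(f_1,f_2,f_3)=\left\{\begin{array}{ll}
(\sinh t,\ \cosh t,\ \cosh 2t)&\mbox{in the real case,}\\[2pt]
(\frac14\sinh 2t,\ \frac12\cosh t,\ \frac12\cosh t)&\mbox{in the complex case.}
\end{array}\right.
\end{equation}

The form $\theta_1$ is a constant multiple of the normal connection form, and
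$\theta_2^2+\theta_3^2$ is the pull-back of the metric of $P$. In the real case,
$\theta_3$ at any $\xi'\in S$ measures the component along $J\xi'$. Hence every
metric (\ref{metric}) is invariant under all isometries of $\HH$ preserving $P$,
provided that $f_2=f_3$ in the complex case.

Put $\kappa=2$ in the real case and $\kappa=3/2$ in the complex case. Then $X_1$
turns the fibre of the circle bundle $S/Z_P\to P$ with speed $\kappa$, and
$\kappa\theta_1$ is a connection form of this bundle. Its curvature is
$\pm\kappa$ times that of the tangent bundle of $P$. Let us find the sign.
In the real case a rotation of $P$ turns the tangent and the normal planes in
opposite senses, since for a basis $v_1,v_2$ of $T_oP$ the basis
$v_1,v_2,Jv_1,Jv_2$ is negatively oriented. In the complex case it acts in the
ball model by $(z_1,z_2)\mapsto(e^{i\varphi}z_1,e^{i\varphi/2}z_2)$ with
$P=\{z_2=0\}$, so the senses agree. Integration over $F$ gives a).

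We now compute the curvature of (\ref{metric}). Below $(i,j,k)$ is a cyclic
permutation of $(1,2,3)$. Put $E_0=\partial_t$, $E_i=X_i/f_i$, $a_i=f_i'/f_i$ and
\[
n_1=-\frac{f_1}{f_2f_3},\quad n_2=\frac{f_2}{f_3f_1},\quad
n_3=\frac{f_3}{f_1f_2},\qquad \mu_i=\frac{n_j+n_k-n_i}{2}.
\]
Then $[E_0,E_i]=-a_iE_i$ and $[E_j,E_k]=n_iE_i$. By the Koszul formula the frame
is parallel along $E_0$, and
\[
\nabla_{E_i}E_0=a_iE_i,\quad \nabla_{E_i}E_i=-a_iE_0,\quad
\nabla_{E_i}E_j=\mu_iE_k,\quad \nabla_{E_i}E_k=-\mu_iE_j .
\]
It follows that the curvature operator preserves each of the three planes spanned
by $E_0\wedge E_i$ and $E_j\wedge E_k$. The sectional curvatures of these two
bivectors are $-p_i$ and $-q_i$, and $R(E_j,E_k)E_0=m_iE_i$, where
\begin{align*}
p_i&=a_i'+a_i^2,\\
q_i&=a_ja_k-\mu_i\mu_j-\mu_i\mu_k+\mu_j\mu_k,\\
m_i&=\mu_j(a_k-a_i)+\mu_k(a_j-a_i).
\end{align*}
A tangent plane is given by a bivector
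$\sum(x_iE_0\wedge E_i+y_iE_j\wedge E_k)$ with $\sum(x_i^2+y_i^2)=1$ and
$\sum x_iy_i=0$. Its sectional curvature $K$ satisfies
\begin{equation}\label{K}
-K=\sum_{i=1}^3\,(p_ix_i^2+q_iy_i^2+2m_ix_iy_i).
\end{equation}
The coefficients here are polynomials in $(a,a',n)\in\R^9$. We call a point of
$\R^9$ {\em pinched} if the right hand side of (\ref{K}) lies in $[1,4]$ for all
$x,y$ as above.

\begin{lemma}
Suppose that $a_j=a_k$, $a_j'=a_k'$ and $n_j=n_k$. Put $\nu=n_i/2$ and
$\rho=\nu(a_j-a_i)$. Then
\[
p_j=p_k,\qquad q_i=a_j^2-n_in_j+3\nu^2,\qquad q_j=q_k=a_ia_j-\nu^2 .
\]
The point $(a,a',n)$ is pinched if $p_i,q_i,p_j,q_j\in[1,4]$ and
\begin{align}
3|\rho|&\leq\sqrt{(p_i-1)(q_i-1)}+\sqrt{(p_j-1)(q_j-1)},\label{low}\\
3|\rho|&\leq\sqrt{(4-p_i)(4-q_i)}+\sqrt{(4-p_j)(4-q_j)}.\label{up}
\end{align}
\end{lemma}

\pf We have $\mu_j=\mu_k=\nu$ and $\mu_i=n_j-\nu$. This gives the formulas of the
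lemma, and also $m_i=2\rho$, $m_j=m_k=-\rho$. Since $x_jy_j+x_ky_k=-x_iy_i$, the
mixed terms of (\ref{K}) add up to $6\rho x_iy_i$, and
$(x_j^2+x_k^2)(y_j^2+y_k^2)\geq x_i^2y_i^2$. By the inequality of arithmetic and
geometric means,
\[
-K-1\geq 2|x_iy_i|\Bigl(\sqrt{(p_i-1)(q_i-1)}+\sqrt{(p_j-1)(q_j-1)}-3|\rho|\Bigr).
\]
So (\ref{low}) gives $-K\geq1$. In the same way (\ref{up}) gives $4+K\geq0$.\eop

\begin{lemma}
The metric (\ref{metric}) with
\begin{equation}\label{cap}
(f_1,f_2,f_3)=(\kappa\sinh t,\ \cosh 2t,\ \cosh 2t)
\end{equation}
extends to a smooth metric on the plane bundle associated with $S/Z_P\to P$. Its
sectional curvature lies in $[-4,-1]$.
\end{lemma}

\pf The metric is
$dt^2+\sinh^2t\,(\kappa\theta_1)^2+\cosh^22t\,(\theta_2^2+\theta_3^2)$. It is
smooth along the zero section because $\kappa\theta_1$ is a connection form, the
fibres carry the standard hyperbolic metric, and $\cosh2t$ is even.

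For $t>0$ apply lemma 1 with $i=1$. Writing $C=\cosh2t$, we find $p_1=1$,
$p_2=4$ and
\[
\nu=-\frac{\kappa\sinh t}{2C^2},\qquad
\rho=\frac{\kappa(2-C)\cosh t}{2C^3},
\]
\[
q_1=4-3(C^{-2}-\nu^2),\qquad q_2=2+2C^{-1}-\nu^2 .
\]
Since $\kappa\leq2$ and $|2-C|\leq C$,
\[
\nu^2+\rho^2\leq\frac{\sinh^2t+\cosh^2t}{C^4}=C^{-3}.
\]
Hence $q_1,q_2\in[1,4]$. Inequality (\ref{low}) becomes
$3\rho^2+\nu^2\leq1+2C^{-1}$, and (\ref{up}) becomes $\rho^2+\nu^2\leq C^{-2}$.
Both hold, since $C\geq1$. For $t=0$ the bounds follow by continuity.\eop

\begin{lemma}
For every $\varepsilon'\in(0,1)$ there are smooth positive functions
$f_1,f_2,f_3$ on $(0,\infty)$ and numbers $t_0$ and $t_1>\max(0,-t_0)$ with the
following properties. The triple $f(t)$ equals (\ref{cap}) for small $t$, and
$f(t+t_0)$ equals (\ref{tube}) for $t\geq t_1$. In the complex case $f_2=f_3$.
The sectional curvature of (\ref{metric}) lies in
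$[-4-\varepsilon',-1+\varepsilon']$.
\end{lemma}

\pf Put $s=3$ in the real case and $s=1$ in the complex case, and let $j,k$ be
the other two indices. Let $d\in\R^3$ be the vector with $d_s=2$, $d_j=d_k=1$.
Consider the compact subsets of $\R^9$
\begin{align*}
\Omega_1&=\{a\in[1,2]^3,\ a'=0,\ n=0\},\\
\Omega_2&=\{a=d,\ a'=0,\ n_j=n_k=0,\ |n_s|\leq2\}.
\end{align*}
The points of $\Omega_1$ are pinched by (\ref{K}). On $\Omega_2$ lemma 1 applies
with $i=s$ and
\[
|\rho|=|\nu|\leq1,\quad p_s=4,\quad q_s=1+3\nu^2,\quad p_j=1,\quad q_j=2-\nu^2 .
\]
Here (\ref{low}) is an equality and (\ref{up}) reads $3\nu^2\leq2+\nu^2$. So these
points are pinched too. By continuity the required curvature bounds hold on a
neighbourhood $U$ of $\Omega_1\cup\Omega_2$.

We work with $u=(\log f_1,\log f_2,\log f_3)$. Then $a=u'$ and
$|n_i|=e^{l_i(u)}$, where $l_i(u)=2u_i-u_1-u_2-u_3$. For the triples (\ref{cap})
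and (\ref{tube}) the path $u(t)$ is asymptotic, respectively, to
\begin{align*}
A(t)&=t\,(1,2,2)+(\log(\kappa/2),-\log2,-\log2),\\
B(t)&=t\,d-\log2\cdot\left\{\begin{array}{ll}
(1,1,1)&\mbox{in the real case,}\\ (3,2,2)&\mbox{in the complex case.}
\end{array}\right.
\end{align*}
The differences tend to zero as $t\to\infty$ together with their first two
derivatives. The line $B(\R)$ is given by the equations $u_j=u_k$,
$l_s(u)=\log2$.

Take a small $\eta>0$ and then a number $T$ much greater than $1/\eta$. Define a
piecewise linear path $w(t)$ in four steps.
\begin{enumerate}
\item For $t\leq T$ put $w=A$. The derivatives of $l_1,l_2,l_3$ along this part
are $-3,-1,-1$.
\item In the real case continue with velocity $(2,1,2)$ until $w_1=w_2$. The
derivatives of $l_1,l_2,l_3$ are now $-1,-3,-1$. In the complex case omit this
step. In both cases we now have $w_j=w_k$.
\item Continue with $w_s'=2+\eta$, $w_j'=w_k'=1$ until $l_s=\log2$. Here $l_s$
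increases with speed $\eta$, while $l_j$ and $l_k$ decrease.
\item We have reached the line $B(\R)$. Continue along it with velocity $d$, so
that $w(t)=B(t-t_0)$ for some $t_0$.
\end{enumerate}
Each bounded segment lasts at least $T-O(1)$. On the last ray $t-t_0\geq2T$,
because $w_2\geq2T-\log2$ there.

Convolve $w$ with a smooth even nonnegative function which has integral 1, is
supported in $[-1/\eta,1/\eta]$ and is bounded by $\eta$. This changes $w$ only
within time $1/\eta$ of its corners. The new path has velocity in $[1,2+\eta]^3$
and acceleration $O(\eta)$, and still satisfies $l_s\leq\log2$ for $t\geq T/2$.
Using a fixed cut-off function, join it on $[T/2,T/2+1]$ to the exact path
(\ref{cap}). On a unit interval after the last smoothed corner, join it in the
same way to the exact path (\ref{tube}) shifted by $t_0$. These two corrections
tend to zero in the $C^2$-norm as $T\to\infty$. Let $u$ be the resulting path. In
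the complex case it satisfies $u_2=u_3$.

For $t\leq T/2$ the curvature is controlled by lemma 2. Let $T'$ be the moment
$1/\eta$ after the beginning of step 3. For $T/2\leq t\leq T'$ all $l_i(u)$ are at
most $-T/2+O(1)$, so $(a,a',n)$ is within $O(\eta)+o(1)$ of $\Omega_1$. Here
$o(1)$ refers to $T\to\infty$. For $t\geq T'$ the same bound holds for $l_j$ and
$l_k$, while $|a-d|\leq\eta+o(1)$ and $|n_s|\leq2+o(1)$. So $(a,a',n)$ is within
$O(\eta)+o(1)$ of $\Omega_2$. Thus for small $\eta$ and large $T$ it lies in $U$
for all $t\geq T/2$.\eop

Choose $\varepsilon'$ with $(4+\varepsilon')/(1-\varepsilon')\leq4+\varepsilon$.
Apply lemma 3 to both kinds of mirrors, with a common $t_1$, and let $D>t_1$. The
$D$-neighbourhoods of the mirrors are disjoint. On each of them use the metric of
lemma 3, composed with a diffeomorphism $[0,D]\to[0,D+t_0]$ of the radial
coordinate which is the identity near 0 and the shift by $t_0$ on $[t_1,D]$.
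Elsewhere keep the metric of $\HH$. The result is $\Lambda$-invariant, and by
lemma 2 it descends to a smooth metric on $M$. Multiplying it by
$1-\varepsilon'$ we obtain b).

To prove c), use the metric before this rescaling. On $\HH$ the Gauss--Bonnet and
signature forms are $c_0$ and $c_0/3$ times the volume form, for a constant
$c_0>0$. Let $V$ be the volume of the part of $M$ outside the tubes $t\leq t_1$.
Let $W=2\pi\sum|\chi(F)|\geq2\pi$ be the total area of the images of the mirrors,
measured in curvature $-1$. The metric on the tubes is locally homogeneous along
the mirrors. Hence
\[
|\chi(M)-c_0V|\leq c_1W,\qquad |\sigma(M)-c_0V/3|\leq c_1W,
\]
where $c_1$ does not depend on $D$ or $\Lambda$. The shells $t_1\leq t\leq D$ show
that $V\geq c(D)W$, where $c(D)\to\infty$ as $D\to\infty$. Therefore
\[
b^\pm(M)=\frac{\chi(M)\pm\sigma(M)}{2}-1+b_1(M)
\geq\Bigl(\frac{c_0\,c(D)}{3}-c_1\Bigr)W-1 .
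\]
This is at least $b$ when $D$ is large. Theorem 2 is proved.

\section{Proof of theorem 1}

We use the following two results. In both of them $Y$ is a smooth closed oriented
4-manifold with $b^+(Y)\geq2$.
\begin{description}
\item[Adjunction inequality] \cite{KM,OS}. If some Seiberg--Witten invariant of
$Y$ is nonzero, then every smoothly embedded closed oriented surface $F$ of
positive genus with $F\circ F\geq0$ satisfies $F\circ F\leq-\chi(F)$.
\item[Taubes' theorem] \cite{T}. If $Y$ has a symplectic form inducing its
orientation, then the Seiberg--Witten invariant of the canonical
spin$^c$ structure is $\pm1$.
\end{description}

Fix $\varepsilon>0$ and $b\geq2$, and let $D$ be given by theorem 2. We shall find
a $D$-separated group $\Lambda$ with $b_1(\HH/\Lambda)>0$ which has a real mirror
and a complex mirror with orientable images.

Put $\omega=e^{2\pi i/3}$, $\OO_0=\Z[\sqrt2]$, $\OO=\OO_0[\omega]$ and
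$\delta=1-\sqrt2$. In this section a prime on an element of $\OO_0$ denotes the
substitution $\sqrt2\mapsto-\sqrt2$. The units of $\OO_0$ are $\pm\delta^j$, and
$\delta<0<\delta'$. Since the discriminants $8$ and $-3$ are coprime, $\OO$ is the
ring of integers of $E={\bf Q}(\sqrt2,\omega)$, and $E$ has discriminant $576$. The
Minkowski bound is $36/\pi^2<4$. There are no ideals of norm 2 or 3, because
$x^2+x+1$ has no root in $\F_2$ and $x^2-2$ has no root in $\F_3$. So $\OO$ is a
principal ideal domain. Its roots of unity are $\pm\omega^j$. The field
$\OO/(\omega-1)=\OO_0/3$ is $\F_9$, and complex conjugation acts on it trivially.
The element $\delta$ is not a square in $\F_9$, since its norm is $-1$.

Realize $\HH$ as the space of negative lines for the Hermitian form
\[
h(x,y)=x_1\bar y_1+x_2\bar y_2+\delta\,x_3\bar y_3
\]
on $\C^3$, with standard basis $e_1,e_2,e_3$. This form is unimodular on $\OO^3$,
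and its Galois conjugate is positive definite. By \cite{BH} the group
$\Gamma=U(h)\cap GL_3(\OO)$ is a cocompact lattice in $U(h)$. Let $\cj$ be the
coordinatewise conjugation, and let $\hat\Gamma$ be the group generated by
$\Gamma$ and $\cj$. It acts on $\HH$ properly and cocompactly.

We regard $\hat\Gamma$ as a group of automorphisms of $\OO^3\cong\Z^{12}$, and
understand congruences between its elements accordingly. For $N\geq3$ let
$\Gamma(N)$ consist of the elements congruent to 1 modulo $N$. This is a normal
subgroup of finite index in $\hat\Gamma$. It lies in $\Gamma$, since
$\bar\omega\not\equiv\omega\pmod N$, and it is torsion free by Minkowski's lemma.
A vector $w\in\OO^3$ with $h(w,w)=1$ defines a complex reflection $r_w\in\Gamma$,
\[
r_w(z)=z+(\omega-1)h(z,w)\,w .
\]

The next lemma is needed only for the inequality $b_1>0$. The restriction
argument in its proof is of the kind used by Oda \cite{O}.

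\begin{lemma}
There are a multiple $N_0$ of $72$ and a nonzero holomorphic 1-form $\alpha$ on
$\HH$ invariant under $\Gamma(N_0)$ and $r_{e_1}$.
\end{lemma}

\pf By a theorem of Kazhdan \cite{K} (see also \cite[VIII.5]{BW}), the manifold
$\HH/\Gamma(N_1)$ has positive first Betti number for some $N_1$. It is compact
K\"ahler, so there is a nonzero $\Gamma(N_1)$-invariant holomorphic 1-form
$\alpha_1$ on $\HH$. The group $U(h)$ acts transitively on complex tangent lines
of $\HH$, and $U(h)\cap GL_3(E)$ is dense in it by the Cayley transform. Hence
for some $g\in U(h)\cap GL_3(E)$ the form $g^*\alpha_1$ has nonzero restriction to
the mirror of $r_{e_1}$. This form is invariant under $g^{-1}\Gamma(N_1)g$, which
contains $\Gamma(N_0)$ for sufficiently divisible $N_0$. Let $\alpha$ be its
average over the powers of $r_{e_1}$. Averaging preserves
$\Gamma(N_0)$-invariance and does not change the restriction to the mirror.\eop

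Next we choose a prime. Let $Q\subset\HH$ be a compact set whose
$\hat\Gamma$-translates cover $\HH$. Let $\Phi$ be the finite set of elements of
$\hat\Gamma$ having a fixed point at distance at most $2D$ from $Q$. In each
infinite group generated by two elements of $\Phi$ select seven distinct elements.
Take a prime $p\equiv1\pmod8$, not dividing $N_0$, so large that each of these
sets of seven elements remains distinct modulo $p$. Put $N=pN_0$.

Choose integers $v_1,v_2$ such that $q=v_1^2+v_2^2$ is a quadratic non-residue
modulo $p$, and put $v=(v_1,v_2,0)$. The norm form of $\Z[\omega]$ is
nondegenerate modulo $p$. By Hensel's lemma there is therefore
$\lambda\in\Z_p\otimes\Z[\omega]$ with $\lambda\bar\lambda q=1$, where $\Z_p$ is
the ring of $p$-adic integers. The matrix
\[
\left(\begin{array}{ccc}
\lambda v_1&-\bar\lambda v_2&0\\ \lambda v_2&\bar\lambda v_1&0\\ 0&0&1
\end{array}\right)
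\]
preserves $h$ and has determinant 1. The algebraic group $SU(h)$ over
${\bf Q}(\sqrt2)$ is absolutely almost simple, simply connected and noncompact at
one real place. By strong approximation \cite[Theorem 7.12]{PR}, its rational
points are dense in its finite adelic points. So there is $\gamma\in\Gamma$
congruent to this matrix modulo $p$ and to 1 modulo $N_0$. Put $w=\gamma e_1$ and
$r=r_w$. Then
\[
r\equiv r_{e_1}\pmod{N_0},\qquad
r(z)\equiv z+(\omega-1)q^{-1}h(z,v)\,v\pmod p .
\]
Since $e_1$ and $v$ are real, $\cj\circ r\circ\cj\equiv r^{-1}\pmod N$.

Let $\Lambda$ be the group generated by $\Gamma(N)$, $\cj$ and $r$. Then
$\Lambda/\Gamma(N)\cong S_3$, and the antilinear elements of $\Lambda$ are those
mapped to transpositions. Every finite subgroup of $\Lambda$ embeds in $S_3$. In
particular an element of order 2 is antilinear, so it is a real reflection.

\begin{lemma}
Every element $g\in\Lambda$ of order 3 is a complex reflection. No antilinear
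element of $\Lambda$ preserves its mirror.
\end{lemma}

\pf Replacing $g$ by its inverse if necessary, assume that $g\equiv r\pmod N$.
The trace of $g$ is a sum of three cube roots of unity, and it is congruent to
$2+\omega$ modulo $N$. As $N>6$, it equals $2+\omega$. So the eigenvalues of $g$
are $1,1,\omega$.

The map $\pi=(g-1)/(\omega-1)$ is the orthogonal projection onto the
$\omega$-eigenline. Since $\omega-1$ divides 3, the matrix of $\pi$ has entries in
$\OO$, and
\[
\pi(z)\equiv h(z,w)\,w\pmod{N/3}\qquad\mbox{for } z\in\OO^3 .
\]
Thus $\pi(\OO^3)$ is an orthogonal direct summand of the unimodular lattice
$\OO^3$. It equals $\OO u$ for some vector $u$, and $h(u,u)$ is a unit of $\OO_0$.
From $u=\pi(u)$ we see that $u$ is a multiple of $e_1$ modulo 3 and a multiple of
$v$ modulo $p$.

We have $h(u,u)'>0$, so $h(u,u)=\delta^j$ for some $j$. Modulo 3 this number has
the form $\mu\bar\mu$, so it is a square in $\F_9$. Hence $j$ is even, and after
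rescaling $u$ we may assume that $h(u,u)=1$. Thus $g=r_u$ is a complex reflection.

Suppose that an antilinear element $a\in\Lambda$ preserves the mirror of $g$.
Multiplying $a$ by a power of $g$, we may assume that $a\equiv\cj\pmod N$. The map
$a$ preserves $\C u\cap\OO^3=\OO u$. So $a(u)=\zeta u$ with $\zeta\in\OO$ and
$\zeta\bar\zeta=1$. Since $E$ is abelian over ${\bf Q}$, all Galois conjugates of
$\zeta$ have modulus 1. By Kronecker's theorem $\zeta$ is a root of unity.
Multiplying $u$ by a power of $\omega$, we arrange that $\zeta=\pm1$. Then
$\bar u\equiv\pm u\pmod N$. The sign is plus, because $\bar u=u\neq0$ in $\F_9^3$.

Write $u\equiv(\mu_0+\mu_1\omega)v\pmod p$ with $\mu_0,\mu_1\in\OO_0$. The number
$\omega-\bar\omega$ and one of $v_1,v_2$ are invertible modulo $p$. So the
congruence $\bar u\equiv u$ gives $\mu_1\equiv0$, and therefore
\[
1=h(u,u)\equiv\mu_0^2\,q\pmod p .
\]
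Since $p\equiv1\pmod8$, there is a ring homomorphism $\OO_0\to\F_p$. Applying it,
we find that $q$ is a square modulo $p$. This contradicts the choice of $v$.\eop

By lemma 5 the group $\Lambda$ has no subgroup isomorphic to $S_3$, since an
involution of such a subgroup would preserve the mirror of its elements of
order 3. So every nontrivial finite subgroup of $\Lambda$ is generated by one
reflection. This applies to stabilizers of points, and it also shows that
$\Lambda$ acts on $\HH$ effectively.

Suppose that the mirrors of reflections $g_1,g_2\in\Lambda$ are at distance at
most $2D$. Then the pair $g_1,g_2$ is conjugate in $\hat\Gamma$ to a pair of
elements of $\Phi$. The group generated by this pair has at most six elements
modulo $p$. By the choice of $p$ it is finite. Hence $g_1$ and $g_2$ are powers of
one reflection, and their mirrors coincide. Thus $\Lambda$ is $D$-separated.

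Put $M=\HH/\Lambda$. Let $F_+$ and $F_-$ be the images in $M$ of the mirrors of
$\cj$ and $r$ respectively. That congruence conditions can force the
orientability of geodesic submanifolds is known from \cite{MR}. In our case there
is a direct argument.

\begin{lemma}
The surfaces $F_+$ and $F_-$ are orientable.
\end{lemma}

\pf By lemma 5 the stabilizer of the mirror of $r$ acts on it holomorphically. So
$F_-$ is orientable.

The mirror $P$ of $\cj$ is the space of negative lines in $\R^3$. Its stabilizer
in $\Lambda$ is the centralizer of $\cj$. A transposition generates its own
centralizer in $S_3$. Hence $\Lambda_P$ is generated by $\cj$ and the real
matrices $g\in\Gamma(N)$. The determinant of such a matrix is $\pm1$ and is
congruent to 1 modulo $N$, so it equals 1. Write $g(e_3)=(x,y,z)$. It suffices to
prove that $z>0$, for then $g\in SO_0(2,1)$.

We have $x^2+y^2=\delta(1-z^2)$. Since $\delta<0<\delta'$, this gives $|z|\geq1$
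and $|z'|\leq1$. Put $\tau=(1+z)/2$. As 8 divides $N$, the numbers $x/2$, $y/2$,
$\tau$ lie in $\OO_0$, and
\[
\tau\equiv1\pmod4,\qquad (x/2)^2+(y/2)^2=\delta\,\tau(1-\tau).
\]
We may assume that $\tau\neq1$. A prime ideal dividing $\tau$ divides neither 2
nor $1-\tau$. If its norm is congruent to 3 modulo 4, then $-1$ is not a square in
its residue field. In this case it divides a nonzero sum of two squares, and
hence $\tau$, to an even order. It follows that $|\tau\tau'|\equiv1\pmod4$. But
also $\tau\tau'\equiv1\pmod4$, so $\tau\tau'>0$. Since $\tau'\geq0$, we get
$\tau>0$. This means that $z>-1$, and therefore $z\geq1$.\eop

Let us show that $b_1(M)>0$. The manifold $M$ is the quotient of the compact
K\"ahler surface $X=\HH/\Gamma(N)$ by $S_3$. So $H^1(M;\C)$ is the invariant part
of $H^1(X;\C)$. The form $\alpha$ of lemma 4 descends to $X$, and it is invariant
under $r$ because $r\equiv r_{e_1}\pmod{N_0}$. Since $\cj$ normalizes the subgroup
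of $S_3$ generated by $r$, the form $\alpha+\cj^*\alpha$ is $S_3$-invariant. It is
the sum of a nonzero holomorphic form and an antiholomorphic form. By the Hodge
decomposition it represents a nonzero class.

By theorem 2 the manifold $M$ has a metric with sectional curvature in
$[-4-\varepsilon,-1]$, and $b^\pm(M)\geq b\geq2$. Since $b$ is arbitrary, we obtain
infinitely many homeomorphism types.

Now let $M'\to M$ be a finite covering. The pull-back in real cohomology
multiplies the intersection form by the degree, so $b^\pm(M')\geq2$. Let $F'_\pm$
be a component of the preimage of $F_\pm$. It is an embedded orientable surface of
negative Euler characteristic. Its self-intersection and its Euler characteristic
are obtained from those of $F_\pm$ by multiplication by the degree of
$F'_\pm\to F_\pm$. Hence, for the orientation of $M'$ induced from $\HH$,
\[
F'_+\circ F'_+=-2\chi(F'_+)>-\chi(F'_+)>0 ,
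\]
and for the opposite orientation
\[
F'_-\circ F'_-=-\tfrac32\chi(F'_-)>-\chi(F'_-)>0 .
\]
In both cases the adjunction inequality shows that all Seiberg--Witten invariants
vanish. This proves a). A symplectic form on $M'$ would induce one of the two
orientations, so b) follows from Taubes' theorem. Theorem 1 is proved.

\medskip
\noindent{\em\underline{Remark}}. The classical obstructions to a symplectic form
do not give theorem 1. Since $b_1(M)>0$, there are coverings $M'$ of degree
divisible by 4. For them $2\chi+3\sigma\equiv\sigma\pmod8$ in either orientation.
As $b^\pm(M')\geq2$, the intersection form splits off a hyperbolic plane, and so
it has a characteristic vector of square $2\chi+3\sigma$. By Wu's criterion such a
manifold $M'$ is almost complex for both orientations. It also has a cohomology
class of positive square for each of them.

\begin{thebibliography}{BFS}
\bibitem[Ag]{Ag} I.~Agol, The virtual Haken conjecture, {\em Doc. Math.} 18
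(2013), 1045--1087.
\bibitem[AL]{AL} I.~Agol, F.~Lin, Hyperbolic four-manifolds with vanishing
Seiberg--Witten invariants, {\em Contemp. Math.} 760 (2020), 1--8.
\bibitem[An]{An} M.~T.~Anderson, Metrics of negative curvature on vector bundles,
{\em Proc. Amer. Math. Soc.} 99 (1987), 357--363.
\bibitem[BFS]{BFS} L.~Battista, L.~Ferrari, D.~Santoro, Dodecahedral L-spaces and
hyperbolic 4-manifolds, arXiv preprint, 2022.
\bibitem[B]{B} I.~Belegradek, Complex hyperbolic hyperplane complements,
{\em Math. Ann.} 353 (2012), 545--579.
\bibitem[BH]{BH} A.~Borel, Harish-Chandra, Arithmetic subgroups of algebraic
groups, {\em Ann. of Math.} 75 (1962), 485--535.
\bibitem[BW]{BW} A.~Borel, N.~Wallach, {\em Continuous cohomology, discrete
subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc.,
2000.
\bibitem[FV]{FV} S.~Friedl, S.~Vidussi, Twisted Alexander polynomials detect
fibered 3-manifolds, {\em Ann. of Math.} 173 (2011), 1587--1643.
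\bibitem[GT]{GT} M.~Gromov, W.~Thurston, Pinching constants for hyperbolic
manifolds, {\em Invent. Math.} 89 (1987), 1--12.
\bibitem[K]{K} D.~Kazhdan, Some applications of the Weil representation,
{\em J. Analyse Math.} 32 (1977), 235--248.
\bibitem[KM]{KM} P.~B.~Kronheimer, T.~S.~Mrowka, The genus of embedded surfaces
in the projective plane, {\em Math. Res. Lett.} 1 (1994), 797--808.
\bibitem[L]{L} C.~LeBrun, Hyperbolic manifolds, harmonic forms, and
Seiberg--Witten invariants, {\em Geom. Dedicata} 91 (2002), 137--154.
\bibitem[Ma]{Ma} A.~Marin, Quelques remarques sur les courbes alg\'ebriques planes
r\'eelles, {\em Publ. Math. Univ. Paris VII} 9 (1980), 51--68.
\bibitem[Mi]{Mi} G.~Mikhalkin, Extensions of Rokhlin congruence for curves on
surfaces, arXiv preprint, 1992.
\bibitem[MR]{MR} J.~J.~Millson, M.~S.~Raghunathan, Geometric construction of
cohomology for arithmetic groups I, {\em Proc. Indian Acad. Sci. Math. Sci.} 90
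(1981), 103--123.
\bibitem[M1]{M1} B.~Minemyer, Real hyperbolic hyperplane complements in the
complex hyperbolic plane, {\em Adv. Math.} 338 (2018), 1038--1076.
\bibitem[M2]{M2} B.~Minemyer, Complex hyperbolic Gromov--Thurston metrics and
almost 1/4-pinched K\"ahler manifolds, arXiv preprint, 2023.
\bibitem[O]{O} T.~Oda, A note on the Albanese variety of an arithmetic quotient of
the complex hyperball, {\em J. Fac. Sci. Univ. Tokyo Sect. IA} 28 (1981),
481--486.
\bibitem[OS]{OS} P.~Ozsv\'ath, Z.~Szab\'o, Higher type adjunction inequalities in
Seiberg--Witten theory, {\em J. Differential Geom.} 55 (2000), 385--440.
\bibitem[PR]{PR} V.~Platonov, A.~Rapinchuk, {\em Algebraic groups and number
theory}, Academic Press, 1994.
\bibitem[T]{T} C.~H.~Taubes, The Seiberg--Witten invariants and symplectic forms,
{\em Math. Res. Lett.} 1 (1994), 809--822.
\bibitem[W]{W} S.~Wang, {\em Gauge theory and involutions}, D.Phil. thesis,
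Oxford, 1990.
\end{thebibliography}

\end{document}
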